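\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\def\mn{\medskip\noindent}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Exm}[Theo]{Example}

\begin{document}
\title{A Beta coalescent for the genealogy of\\ directed polymers on a large torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A directed polymer describes a population that migrates and reproduces in a random environment, and the polymer paths are its ancestral lines. We consider a torus of side $L$ in dimension $d\ge3$, at any temperature strictly between the $L^2$ threshold and the critical point. Here the partition function in infinite space has a tail exponent $p\in(1+2/d,2)$. We show that on the time scale $L^{d(p-1)}$ the genealogy converges to the Beta$(2-p,p)$-coalescent. We also show that the logarithm of the partition function converges to a L\'evy process, and that the finite-size correction to the free energy is asymptotic to a constant times $L^{-d(p-1)}$. All three results come from rare bursts of local growth, which affect the population in the same way as recurrent selective sweeps.
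\end{abstract}

\section{Introduction}

This paper identifies the tree formed by the paths of a directed polymer on a large torus in three or more dimensions. We begin with the model, which we present as a population. Space is either $\Z^d$ or the torus $(\Z/L\Z)^d$, which has $N=L^d$ sites. We take $L$ odd, so that simple random walk on the torus is aperiodic, and write $P$ for the transition matrix of the walk. Let $\omega(t,x)$ be i.i.d.\ nonconstant random variables such that $\lambda(\theta)=\log \EE[e^{\theta\omega}]$ is finite for all real $\theta$. For $\beta>0$, the weights $\eta(t,x)=e^{\beta\omega(t,x)-\lambda(\beta)}$ have mean one. Starting from a summable function $f_0=f\ge0$, define
\begin{equation}\label{model}
v_t=Pf_{t-1},\qquad f_t(x)=\eta(t,x)v_t(x).
\end{equation}
Thus in each generation the population first migrates and is then multiplied by the local weight. We write $|f|$ for the $\ell^1$ norm of $f$. The total mass $|f_t|$ is the partition function of the polymer. On the torus we denote it by $Z_t$.

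To define the genealogy, let each occupied site $(t,x)$ choose the parent $(t-1,x')$ with probability $f_{t-1}(x')P(x',x)/v_t(x)$, independently given the weights. If a site at time $H$ is sampled with probability $f_H(x)/Z_H$, then its ancestral line has the distribution
\begin{equation}\label{polymer}
\mu(x_0,\dots,x_H)=\frac{f(x_0)}{Z_H}\prod_{t=1}^H P(x_{t-1},x_t)\eta(t,x_t),
\end{equation}
which is the polymer measure. Several ancestral lines, followed backwards in time, are independent polymer paths until they meet, and then they coalesce. Two questions arise as $L\to\infty$. What tree do these lines form? And how does the free energy $F_L=\lim_{t\to\infty}t^{-1}\log Z_t$ depend on $L$? This limit exists almost surely and in $L^1$, is not random, and does not depend on $f\neq0$ (see Furstenberg and Kesten (1960)).

Without disorder the lines are coalescing random walks, and Cox (1989) obtained Kingman's coalescent, on the time scale $L^d$ when $d\ge3$. Brunet, Derrida, and Simon (2008) raised the problem of classifying the trees of directed polymers. They studied optimal paths numerically in several dimensions and compared them with the Bolthausen--Sznitman coalescent of the mean-field theory. Cortines (2016) proved convergence to that coalescent in a solvable mean-field model. The dependence of the free energy on $L$ was considered by Eckmann and Wayne (1989), who found the limit for $d\ge3$ and small noise, and by Krug and Meakin (1990), who related the correction to the roughness exponent. In one dimension much is known for the continuum model (see Brunet and Derrida (2000) and Dunlap, Gu, and Komorowski (2023)). Gu and Komorowski (2024) proved a central limit theorem on a fixed torus in any dimension.

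When $d\ge3$ there are two thresholds. The partition function on $\Z^d$ is bounded in $L^2$ for $\beta<\beta_2$ (see Bolthausen (1989)), and it has a positive limit for $\beta<\beta_c$. Between the thresholds, second moment calculations break down. Junk (2022) found the fluctuation exponent of spatial averages in this range and explained it by rare high peaks of the partition function. Junk and Lacoin (2024) showed that the limiting partition function has a tail of order $u^{-p}$, and local limit theorems were proved by Junk (2023) and Junk and Lacoin (2026). These results concern infinite space. To our knowledge, neither the genealogy on the torus nor the order of $F_L$ has been determined for any $\beta$ in this range.

We answer both questions for all $\beta\in(\beta_2,\beta_c)$. The guiding idea comes from Durrett and Schweinsberg (2005), who studied a population with recurrent selective sweeps. A sweep is so short that it is instantaneous on the time scale of the genealogy. Sweeps occur at the times of a Poisson process, and at each one the lineages flip coins to decide which of them merge. The limit is therefore one of the coalescents with multiple collisions of Pitman (1999) and Sagitov (1999). Our model has no mutations, but a run of good weights in a small region can produce a family with $y$ times the mass of the rest of the population. We will call this a sweep. We show that sweeps larger than $y$ occur at a rate proportional to $N^{1-p}y^{-p}$, that each lineage is caught by a sweep of size $y$ with probability $y/(1+y)$, and that the lineages which are caught merge.

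The limit is the Beta coalescent that Schweinsberg (2003) obtained from heavy-tailed offspring distributions, and that Birzu, Hallatschek, and Korolev (2021) proposed for some expanding populations. Here all moments of the weights are finite and the heavy tail is created by the dynamics. Consequently, most of the work goes into finding the rate of the sweeps and showing that they do not interact. We do not treat $\beta\le\beta_2$ or $\beta\ge\beta_c$.

Section 2 describes the sweeps and states the convergence theorem for the genealogy. In section 3 we apply this description to the free energy. Section 4 contains moment estimates, and in section 5 we find the rate of the sweeps by a renewal argument. The remaining proofs are in section 6.

\section{Convergence to a Beta coalescent}

Subsection 2.1 collects what we need to know about the model on $\Z^d$. We consider one sweep in subsection 2.2 and repeated sweeps in subsection 2.3, and we give the main theorem and two examples in subsection 2.4. Throughout, $d\ge3$, and $\cF_t$ is the $\sigma$-field generated by the weights up to time $t$. Positive constants $c$ and $C$ may change from line to line but do not depend on $L$ or on the initial state.

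\subsection{The weak disorder phase}

Consider (\ref{model}) on $\Z^d$ with $f=\delta_0$, and let $W_t=|f_t|$. This is a nonnegative martingale, so it has a limit $W_\infty$. There is a $\beta_c\in(0,\infty]$ such that $W_\infty>0$ a.s.\ for $\beta<\beta_c$ and $W_\infty=0$ a.s.\ for $\beta>\beta_c$ (see Comets and Yoshida (2006)). Let $\beta_2=\sup\{\beta:\sup_t\EE[W_t^2]<\infty\}$. We assume that $\beta_2<\infty$, and then it is known that $\beta_2<\beta_c$ (see Junk and Lacoin (2024) for references). Part 1 of the next result is from Junk and Lacoin (2024), and part 2 follows from Theorem 2.1 of Comets, Shiga, and Yoshida (2003).

\begin{Prop}\label{known}
Suppose $0<\beta<\beta_c$.
\begin{enumerate}
\item There is a number $p=p(\beta)\in[1+2/d,\infty)$ such that for $u\ge1$,
\begin{equation}\label{JL}
cu^{-p}\le\PP(W_\infty>u)\le\PP\Big(\sup_tW_t>u\Big)\le Cu^{-p}.
\end{equation}
Furthermore, $p(\beta_2)=2$.
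\item We have $\max_xv_t(x)\to0$ a.s.
\end{enumerate}
\end{Prop}

We need strict inequalities for $p$. Junk (2023) obtained them from hypercontractivity when $\omega$ takes finitely many values. In section 4 we extend this approach to all of our environments.

\begin{Lemma}\label{strict}
If $\beta_2<\beta<\beta_c$, then $1+2/d<p(\beta)<2$.
\end{Lemma}

From now on, fix $\beta\in(\beta_2,\beta_c)$. We use three time scales,
\[
\ell=\lfloor L^{(2-p)/10}\rfloor,\qquad m=\ell\,\lceil L^2(\log L)^2/\ell\rceil,\qquad T=N^{p-1}=L^{d(p-1)}.
\]
The first is long enough for a sweep to be completed, the second is long enough for its descendants to spread over the torus, and the third is the time between sweeps. Lemma \ref{strict} gives $\ell\ll m\ll T\ll N$.

\subsection{The size of a single sweep}

A {\em cell} $Q$ is the product of a time interval $\{s+1,\dots,s+\ell\}$ and a cube of side $\ell^2$. It has $|Q|=\ell^{2d+1}\le N^{(2-p)/4}$ sites. Let $B$ be the set of points of the cube at distance more than $\ell$ from its complement. Run (\ref{model}) for $\ell$ steps, starting from $1_B$ at time $s$. This process does not leave the cube. For $z=(t,x)\in Q$, let $V(z)$ be its value of $v_t(x)$. Its gain in mass, divided by $N$, is
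\[
y_Q=\frac1N\sum_{z\in Q}(\eta(z)-1)V(z).
\]
The variable $y_Q$ depends only on the weights in $Q$, has mean zero, and is at least $-|Q|/N$. We think of it as the size of the sweep in $Q$.

\begin{Prop}\label{single}
We have $\PP(|y_Q|>y)\le C|Q|N^{-p}y^{-p}$ for all $y>0$. There is a constant $c_*\in(0,\infty)$ such that for all $y>0$,
\[
\lim_{L\to\infty}\frac{N^p}{|Q|}\PP(y_Q>y)=c_*y^{-p}.
\]
\end{Prop}

Let $\nu(dy)=c_*p\,y^{-p-1}dy$ on $(0,\infty)$. If $\psi$ is continuous on $[-1/2,\infty)$ and $|\psi(y)|\le C\min\{y^2,|y|\}$, then
\begin{equation}\label{vague}
\lim_{L\to\infty}\frac{N^p}{|Q|}\EE[\psi(y_Q)]=\int_0^\infty\psi(y)\,\nu(dy).
\end{equation}
Indeed, since $1<p<2$, the first part of the proposition controls the contributions from near $0$ and $\infty$, and the second part gives the rest.

\subsection{Recurrent sweeps}

Place $\lfloor L/\ell^2\rfloor^d$ disjoint cubes of side $\ell^2$ in a grid on the torus. For $j\ge1$, call the times $m+(j-1)\ell<t\le m+j\ell$ the $j$th {\em slab}. Each slab and each cube determine a cell, and the variables $y_Q$ are i.i.d. We put $V(z)=0$ if $z$ is in no cell. Let $\cE_j$ be the product of $1+y_Q$ over all cells in the first $j$ slabs. This is a positive martingale with $\cE_0=1$.

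The number of cells in a time interval of length $sT$ is asymptotic to $sN^p/|Q|$. Let $(X_s,s\ge0)$ be the L\'evy process with
\begin{equation}\label{levy}
\EE[e^{i\theta X_s}]=\exp\bigg(s\int_0^\infty\big((1+y)^{i\theta}-1-i\theta y\big)\,\nu(dy)\bigg).
\end{equation}
By (\ref{vague}), $\log\cE_{\lfloor sT/\ell\rfloor}$ converges in distribution to $X_s$. For sums of i.i.d.\ variables this implies convergence in the Skorohod topology (see Theorem 16.14 of Kallenberg (2002)), so
\begin{equation}\label{Econv}
(\log\cE_{\lfloor sT/\ell\rfloor},s\ge0)\Rightarrow(X_s,s\ge0).
\end{equation}
The next result says that each cell multiplies the population by $1+y_Q$, and that nothing else matters.

\begin{Prop}\label{product}
For each $L$, let $f$ be any probability vector on the torus. Then $\log Z_m$ is tight as $L\to\infty$. If $t=t_L\ge m$ and $t/T$ is bounded, then
\[
\frac{Z_t}{Z_m\,\cE_{\lfloor(t-m)/\ell\rfloor}}\to1\quad\mbox{in probability}.
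\]
\end{Prop}

Because the sequence of initial states is arbitrary, both assertions hold uniformly in $f$.

\subsection{The main theorem and examples}

Let $\Lambda$ be a finite measure on $[0,1]$. The $\Lambda$-coalescent on $\{1,\dots,n\}$ is the Markov process that starts from the partition into singletons and in which, when there are $j$ blocks, any given $k\ge2$ of them merge at rate
\[
\lambda_{j,k}=\int_0^1x^{k-2}(1-x)^{j-k}\,\Lambda(dx).
\]
Start the population on the torus from any nonzero state, which may depend on $L$. At time $H_L$, sample $n$ sites independently from $f_{H_L}/Z_{H_L}$. Let $\Psi_L(s)$ be the partition of $\{1,\dots,n\}$ in which two labels share a block when the corresponding sites have the same ancestor at time $H_L-\lfloor sT\rfloor$.

\begin{Theo}\label{main}
Suppose $d\ge3$, $\beta_2<\beta<\beta_c$, and $H_L/T\to\infty$. As $L\to\infty$, the finite-dimensional distributions of $(\Psi_L(s),s>0)$ converge to those of the $\Lambda$-coalescent with
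\[
\Lambda(dx)=c_*p\,x^{1-p}(1-x)^{p-1}\,dx.
\]
\end{Theo}

Up to a constant time change, this is the Beta$(2-p,p)$-coalescent. The measure $x^{-2}\Lambda(dx)$ is the image of $\nu$ under $y\mapsto y/(1+y)$. In contrast with the limit of Durrett and Schweinsberg (2005), $\Lambda$ has no atom at zero. The reason is that two lineages need a time of order $N\gg T$ to meet without the help of a sweep.

\begin{Exm}
{\em Suppose $\omega$ is standard normal, so that $\beta_2<\beta_c<\infty$. Junk (2023) showed that $p$ is continuous on $[\beta_2,\beta_c]$, with $p(\beta_c)=1+2/d$. Therefore every $p\in(1+2/d,2)$ occurs in Theorem \ref{main}, and $T$ ranges over all powers of $L$ between $L^2$ and $L^d$. Every Beta$(2-p,p)$-coalescent with $1<p<2$ is thus the limiting genealogy of a Gaussian polymer in some dimension.}
\end{Exm}

\begin{Exm}
{\em Brunet, Derrida, and Simon (2008) compared trees by means of ratios of expected coalescence times. For our limit, $\lambda_{3,2}/\lambda_{2,2}=p/2$ and $\lambda_{3,3}/\lambda_{2,2}=1-p/2$. The expected time to the common ancestor of three lineages, divided by that for two, is therefore $(2+3p)/(2+2p)$. This lies strictly between the value $5/4$ for the Bolthausen--Sznitman coalescent and the value $4/3$ for Kingman's coalescent.}
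\end{Exm}

\section{The free energy}

Since $W_\infty>0$, the free energy on $\Z^d$ is zero with our normalization. Thus $F_L$ is itself the finite-size correction. It is governed by the same constant $c_*$ as the genealogy.

\begin{Theo}\label{free}
Under the assumptions of Theorem \ref{main}, the finite-dimensional distributions of $(\log Z_{H_L+\lfloor sT\rfloor}-\log Z_{H_L},s\ge0)$ converge to those of the L\'evy process (\ref{levy}). Furthermore,
\begin{equation}\label{FL}
\lim_{L\to\infty}L^{d(p-1)}F_L=-\frac{c_*\pi}{\sin(\pi(p-1))}.
\end{equation}
\end{Theo}

\begin{proof}
The first assertion follows from (\ref{Econv}) and Proposition \ref{product}, applied to the normalized state at time $H_L-m$.

For the second, let $J=\lceil T/\ell\rceil$, $H=m+J\ell$, and $|f|=1$. We first show that $\log Z_t$ is bounded in $L^2$, uniformly in $f$, in $t\le H$, and in large $L$. Let $\log Z_t=M_t-A_t$ be the Doob decomposition, and let $I_t=\|v_t\|_2^2/|v_t|^2$. Lemma 3.1 of Comets, Shiga, and Yoshida (2003) states that
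\[
cI_t\le A_t-A_{t-1}\le CI_t,\qquad \EE[\log^2(Z_t/Z_{t-1})\,|\,\cF_{t-1}]\le CI_t.
\]
Thus $A$ is increasing, its increments are at most $C$, and $\langle M\rangle\le CA$. Stopping when $A$ first exceeds $K\geq 1$ and applying Chebyshev's inequality to $M$, we get
\[
\PP(A_H>K)\le\frac CK+\PP\Big(\min_{t\le H}Z_t\le e^{-K/2}\Big)\le\frac CK+e^{-K/4}+\PP(Z_H\le e^{-K/4}),
\]
where the last step uses that $Z$ is a nonnegative martingale. By Proposition \ref{product} and (\ref{Econv}), we can fix $K$ so that the right-hand side is at most $1/2$ for all $f$ and all large $L$. The strong Markov property then gives $\PP(A_H>k(K+C))\le2^{-k}$. Hence $\EE[A_H^2]$ and $\EE[M_H^2]$ are bounded, as claimed.

It follows that $\EE[\log(Z_{m+J\ell}/Z_m)]\to\EE[X_1]$ uniformly in $f$. By the Markov property the same holds, uniformly in $k$, for the increment of $\log Z$ between times $m+kJ\ell$ and $m+(k+1)J\ell$. Averaging over $k$ gives $J\ell F_L\to\EE[X_1]$. Finally, integrating by parts,
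\[
\EE[X_1]=\int_0^\infty(\log(1+y)-y)\,\nu(dy)=-c_*\int_0^\infty\frac{y^{1-p}}{1+y}\,dy=-\frac{c_*\pi}{\sin(\pi(p-1))}.\qedhere
\]
\end{proof}

\section{Moment estimates}

We first prove the strict inequalities for $p$, using the differentiation argument of Gross (1975). Write $\Ent(Y)=\EE[Y\log Y]-\EE[Y]\log\EE[Y]$.

\begin{proof}[Proof of Lemma \ref{strict}]
By Proposition \ref{known}, it suffices to show that $p(\beta')>p(\beta)$ whenever $0<\beta'<\beta<\beta_c$. Let $\theta\in[\beta',\beta]$, $r\in[1+1/d,p(\beta)+1]$, and $a\in[0,1]$. The constants below are uniform in these three parameters. Put $\eta=e^{\theta\omega-\lambda(\theta)}$ and $Y=1-a+a\eta$. Since $\EE[Y^r]\ge1$,
\[
\Ent(Y^r)\le\frac{\operatorname{Var}(Y^r)}{\EE[Y^r]}\le\EE[(Y^r-1)^2]\le Ca^2.
\]
On the other hand, if primes denote an independent copy,
\[
\partial_\theta\EE[Y^r]=ra\,\EE[Y^{r-1}\eta(\omega-\partial_\theta\lambda)]
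=\frac{ra}2\,\EE\big[\eta\eta'(Y^{r-1}-(Y')^{r-1})(\omega-\omega')\big]\ge ca^2.
\]
To see the inequality, note that the integrand is nonnegative, and that it is at least $ca$ when $\omega$ and $\omega'$ lie in two fixed disjoint compact intervals of positive probability.

As a function of any one weight, $W_t$ is a multiple of a variable of the form $Y$. The subadditivity of entropy over independent coordinates (see chapter 5 of Ledoux (2001)) therefore gives $\Ent(W_t^r)\le C_0\,\partial_\theta\EE[W_t^r]$ at inverse temperature $\theta$. Here $C_0$ does not depend on $t$, and we may take $C_0\ge\beta$. Now
\[
\partial_r\log\|W_t\|_r=\frac{\Ent(W_t^r)}{r^2\EE[W_t^r]},\qquad
\partial_\theta\log\|W_t\|_r=\frac{\partial_\theta\EE[W_t^r]}{r\EE[W_t^r]}.
\]
Thus for $1+1/d\le r_0<p(\beta)$, the norm $\|W_t\|_r$ is nondecreasing in $\theta$ along the line $r=r_0+(\beta-\theta)/C_0$. At $\theta=\beta$ it is bounded in $t$, so the same is true at $\theta=\beta'$. By (\ref{JL}), $p(\beta')\ge p(\beta)+(\beta-\beta')/C_0$.
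\end{proof}

For $q\in(1+2/d,p)$, let $b=d(q-1)/2>1$ and $\gamma=\min\{1,b-1\}/2$. As $q\uparrow p$, the number $\gamma$ stays away from zero. We may therefore fix $q$, for the rest of the paper, so that
\begin{equation}\label{qchoice}
N^{p-q}\ell^{-\gamma}\to0.
\end{equation}
Note that $N^{1-q}=L^{-2b}$, so $mN^{1-q}\to0$. Also $\EE[\sup_tW_t^q]<\infty$ by (\ref{JL}).

We will use two martingale inequalities. If $M$ is a martingale with $M_0=0$, then the inequalities of Doob and of von Bahr and Esseen (1965) give
\begin{equation}\label{M1}
\EE\Big[\sup_k|M_k|^q\Big]\le C\sum_k\EE|M_k-M_{k-1}|^q.
\end{equation}
Usually $M$ will be a sum of terms $(\eta(z)-1)a(z)$, added one site at a time in order of time, where $a(t,x)$ is $\cF_{t-1}$-measurable. If in this case $\PP(|a(z)|>u)\le c_zu^{-p}$ for all $u>0$, then
\begin{equation}\label{M2}
\PP\Big(\sup_k|M_k|>u\Big)\le Cu^{-p}\sum_zc_z.
\end{equation}
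To prove this, bound the terms with $|a(z)|\le u$ in $L^2$ and the others in $L^1$, using $1<p<2$.

On the torus, let $w_n=(1+n)^{-b}+N^{1-q}$, and on $\Z^d$ let $w_n=(1+n)^{-b}$. Standard Fourier estimates for the walk, together with $\|g\|_q^q\le|g|\,\|g\|_\infty^{q-1}$, give
\begin{equation}\label{heat}
\|P^n\delta_x\|_q^q\le Cw_n,\qquad \|P^n\delta_x-1/N\|_q^q\le C(1+n)^{-b}e^{-cn/L^2},
\end{equation}
where the second bound is for the torus and uses that $L$ is odd. The next lemma shows that the first bound survives the disorder. On $\Z^d$ this also follows from the estimates of Junk (2023). We need it on the torus for times at which the paths wind around.

\begin{Lemma}\label{moment}
We have $\EE\|v_t\|_q^q\le Cw_t|f|^q$ for all $t\ge1$ on $\Z^d$, and for $1\le t\le m$ on the torus when $L$ is large.
\end{Lemma}

\begin{proof}
Assume $|f|=1$, and let $e_t=\EE\|v_t\|_q^q$. Let $\alpha_t$ be the value of $e_t$ on $\Z^d$ when $f=\delta_0$. By Proposition \ref{known} and dominated convergence, $\alpha_t\to0$.

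Let $t=s+r$, with $1\le r<L/2$ in the case of the torus. Write $v_t=f_s\sK$, where the random matrix $\sK$ depends on the weights at times strictly between $s$ and $t$. Each row of $\sK$ is distributed as on $\Z^d$. By time reversal, each column sum $\bar V(y)=\sum_x\sK(x,y)$ has the law of $W_{r-1}$. For a deterministic signed function $g$, we claim that
\begin{equation}\label{kernel}
\EE\|g\sK\|_q^q\le C\min\{\|g\|_q^q,\ \alpha_r|g|^q\},
\end{equation}
with $C$ independent of $r$. The second bound is Minkowski's inequality. For the first, H\"older's inequality gives $|g\sK(y)|^q\le\bar V(y)^{q-1}\sum_x|g(x)|^q\sK(x,y)$, and translation invariance gives $\sum_y\EE[\sK(x,y)\bar V(y)^{q-1}]=\EE[W_{r-1}^q]$.

From (\ref{model}),
\begin{equation}\label{duhamel}
f_s=P^sf+\sum_{a=1}^s\sum_x(\eta(a,x)-1)v_a(x)P^{s-a}\delta_x.
\end{equation}
Multiply by $\sK$, which is independent of $\cF_s$. Apply (\ref{M1}) to each coordinate conditionally on $\sK$, and then use (\ref{heat}) and (\ref{kernel}). This gives
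\begin{equation}\label{boot}
e_{s+r}\le C_1w_s+C_1\sum_{a=1}^se_a\min\{w_{s-a},\alpha_r\},
\end{equation}
where $C_1$ does not depend on $r$. Because $b>1$, $\alpha_r\to0$, and $mN^{1-q}\to0$, we can fix $r$ so that $C_1\sum_n\min\{w_n,\alpha_r\}\le2^{-b-1}$ for large $L$. Here and below, times on the torus are at most $m$.

For $t\le4r$ we have $e_t\le C$. Summing (\ref{boot}) up to any finite time and absorbing the last term shows that $\sum_te_t\le C$. For $t>4r$, split the sum in (\ref{boot}) at $a=t/2$. The terms with $a\le t/2$ have $s-a\ge t/4$, so
\[
e_t\le Cw_t+2^{-b-1}\max_{t/2<a<t}e_a.
\]
Since $w_a\le2^bw_t$ for $a>t/2$, the lemma follows by induction.
\end{proof}

In particular, $\alpha_t\le Ct^{-b}$, and (\ref{M1}) gives
\begin{equation}\label{rate}
\EE|W_\infty-W_t|^q\le Ct^{1-b}.
\end{equation}
We can now show that after time $m$ the population looks locally as if it had recently been flat.

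\begin{Lemma}\label{local}
On the torus, let $t\ge m$ and $1\le r\le\ell$. Let $\bar V$ be the value of $v_t$ for the process started from the constant function $1$ at time $t-r$. For large $L$,
\[
\EE\big[\|v_t-Z_{t-r}\bar V/N\|_q^q\,\big|\,\cF_{t-m}\big]\le CZ_{t-m}^qN^{1-q}r^{1-b}.
\]
\end{Lemma}

\begin{proof}
By the Markov property and linearity, we may assume $t=m$ and $|f|=1$. With $s=m-r$, the function to be estimated is $(f_s-Z_s/N)\sK$. Subtracting the spatial average from (\ref{duhamel}) gives
\[
f_s-Z_s/N=(P^sf-1/N)+\sum_{a=1}^s\sum_x(\eta(a,x)-1)v_a(x)(P^{s-a}\delta_x-1/N).
\]
Arguing as for (\ref{boot}), we bound the expectation by
\[
Ce^{-cs/L^2}+C\sum_{a=1}^se_a\min\big\{(1+s-a)^{-b}e^{-c(s-a)/L^2},\ r^{-b}\big\}.
\]
The first term and the terms with $a<L^2$ add up to at most $Ce^{-c(\log L)^2}$, which is smaller than any power of $L$. For $a\ge L^2$, Lemma \ref{moment} gives $e_a\le CN^{1-q}$, and the sum of the minima is at most $Cr^{1-b}$.
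\end{proof}

The last estimate concerns the first time $\tau(a)=\inf\{t:|f_t|\ge a\}$ that the mass reaches $a$. It is a version, for general initial states, of an overshoot bound of Junk and Lacoin (2024). Let
\[
\chi(\delta)=\sum_{t\ge1}\min\{\delta,t^{-d/2}\}^{p-1}.
\]
Since $p>1+2/d$, this function is bounded and tends to zero as $\delta\to0$.

\begin{Lemma}\label{over}
Consider the process on $\Z^d$, and let $M_t=|f_t|-|f|$ and $1\le n\le\infty$. Suppose $\PP(\sup_{t\le n}|M_t|>u)\le Au^{-p}$ for all $u>0$. Then for $a\ge2|f|$ and $0\le r\le2$,
\[
\EE\big[|f_{\tau(a)}|^r;\ \tau(a)\le n,\ \tau(a)<\infty\big]\le CAa^{r-p}.
\]
The hypothesis always holds with $n=\infty$ and $A=C\chi(\|f\|_\infty/|f|)|f|^p$.
\end{Lemma}

\begin{proof}
We may assume $r=2$ and $n<\infty$. Let $\sigma=\min\{\tau(a),n\}$ and $D_t=M_t-M_{t-1}$. For $t\le\sigma$ we have $|v_t|<a$, so
\[
\EE[D_t^4|\cF_{t-1}]\le C\|v_t\|_2^4\le Ca^2\,\EE[D_t^2|\cF_{t-1}].
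\]
Summing gives $\EE[D_\sigma^4]\le Ca^2\EE[M_\sigma^2]$. If $K\ge2$ and $|M_\sigma|>Ka$, then $|M_\sigma|\le2|D_\sigma|$. Therefore
\[
\EE[M_\sigma^2]\le\EE[M_\sigma^2;|M_\sigma|\le Ka]+\frac{16\,\EE[D_\sigma^4]}{K^2a^2}\le CA(Ka)^{2-p}+\frac C{K^2}\EE[M_\sigma^2].
\]
Taking $K$ large gives $\EE[M_\sigma^2]\le CAa^{2-p}$. The first assertion follows because $|f_\sigma|\le2M_\sigma$ when $\tau(a)\le n$.

For the second, let $W_{t,n}(x)$ be the mass at time $n$ of the process started from $\delta_x$ at time $t$. Telescoping the sums $\sum_xP^tf(x)W_{t,n}(x)$ over $t$ gives
\[
M_n=\sum_{t=1}^n\sum_x(\eta(t,x)-1)P^tf(x)W_{t,n}(x).
\]
With time reversed, this sum has the form required in (\ref{M2}). By (\ref{JL}),
\[
\PP(|M_n|>u)\le Cu^{-p}\sum_{t\ge1}\|P^tf\|_p^p\le Cu^{-p}\chi(\|f\|_\infty/|f|)|f|^p.
\]
Doob's inequality for the submartingale $(|M_t|-u/2)_+$ gives the same bound for the supremum.
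\end{proof}

\section{The rate of sweeps}

In this section we work on $\Z^d$ and prove Proposition \ref{single}. The bounds (\ref{JL}) determine only the order of the rate. To find its dependence on $y$, we need a renewal theorem like the one that Kesten (1973) proved for products of finite random matrices. The renewals will be times at which one local family takes over the population and erases the memory of its shape.

\begin{Lemma}\label{takeover}
There is a probability vector $\varphi$ on $\Z^d$ for which the following hold. Let $\cR_\eps$ be the set of nonzero $f\ge0$ such that $f/|f|$ is within $\ell^1$ distance $\eps$ of a translate of $\varphi$.
\begin{enumerate}
\item For all $\eps,\delta>0$ there are $k$, $\Gamma_0$, and $c_1>0$ such that if $|f|=1$ and $\|f\|_\infty\ge\delta$, then with probability at least $c_1$ we have $f_k\in\cR_\eps$, $|f_k|\ge1$, and $\max_{t\le k}|f_t|\le\Gamma_0$.
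\item For all $\eps>0$ there is an $s_\eps$ such that if $f=\varphi$ and $s\ge s_\eps$, then for some $k$, with positive probability, $f_k\in\cR_\eps$ and $\big|\log|f_k|-s\big|\le\eps$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose points $0<\eta_-<1<\eta_+$ in the support of the weights. Let $\xi_R$ equal $\eta_+$ on $[-R,R]^d$ and $\eta_-$ elsewhere, and let $A_Rf=\xi_RPf$. The operator $A_R$ is similar to the self-adjoint operator $\xi_R^{1/2}P\xi_R^{1/2}$ on $\ell^2$, which is a finite rank perturbation of $\eta_-P$. Let $\zeta_R$ be the norm of the self-adjoint operator. Slowly varying test functions show that $\zeta_R\to\eta_+$, and we consider only $R$ for which $\zeta_R>1$. Then $\zeta_R$ is an eigenvalue. Since $\langle g,Pg\rangle<\|g\|_2^2$ for $g\ne0$, we have $\zeta_R<\eta_+$.

On the even sites, the square of the self-adjoint operator is irreducible, and its essential spectrum lies in $[0,\eta_-^2]$. By the Perron--Frobenius theorem, $\zeta_R^2$ is a simple isolated eigenvalue with a positive eigenfunction. Thus for even $x$,
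\begin{equation}\label{PF}
\zeta_R^{-2k}A_R^{2k}\delta_x\to c_R(x)\varphi_R
\end{equation}
in $\ell^2$, exponentially fast and uniformly in $x$, where $c_R$ is positive and bounded. Consecutive terms differ on at most $(4k+5)^d$ sites. By the Cauchy--Schwarz inequality, (\ref{PF}) also holds in $\ell^1$, uniformly in $x$. Normalize so that $|\varphi_R|=1$, fix one value $R_0$, and let $\varphi=\varphi_{R_0}$.

Next we show that the random weights can imitate any product $A=A_{R_k}\cdots A_{R_1}$. Let $R=\max_iR_i$ and $|f|=1$. Let $f^e$ be the restriction of $f$ to the even sites, let $f'$ be the restriction of $f^e$ to $[-R-k,R+k]^d$, and let $f''=f-f'$. Condition on the event that $|\eta(t,x)-\xi_{R_t}(x)|\le\eps'$ for all $1\le t\le k$ and all $x\in[-R-2k,R+2k]^d$ having the same parity as $t$. This event has positive probability. If $\eps'$ is small, then $|f'_k-Af'|\le1$. Up to time $k$, the process started from $f''$ sees only weights with conditional mean at most one. Its mass is therefore a supermartingale, and is at most $2$ throughout with conditional probability at least $1/2$. Also $|A(f^e-f')|\le1$. Thus, with probability bounded below uniformly in $f$,
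\begin{equation}\label{imitate}
|f_k-Af^e|\le4,\qquad\max_{t\le k}|f_t|\le(\eta_++1)^k+2.
\end{equation}

For part 1, translate so that $f(0)\ge\delta$. By (\ref{PF}), $A_{R_0}^{2k}f^e=\zeta_{R_0}^{2k}(a\varphi+o(1))$ uniformly in $f$, where $a\ge\delta c_{R_0}(0)$. Now apply (\ref{imitate}) to $A_{R_0}^{2k}$ with $k$ large.

For part 2, (\ref{PF}) gives
\[
A_{R_0}^{2k}A_R^{2j}\varphi=\zeta_{R_0}^{2k}\zeta_R^{2j}(a_R\varphi+o(1))\qquad\mbox{as }j,k\to\infty,
\]
where $a_R>0$. The ratios $\log\zeta_R/\log\zeta_{R_0}$ take infinitely many values in a bounded interval. We can therefore choose $R$ so that the ratio is irrational or has as large a denominator as we wish. Then for any $j_0$, the numbers $2k\log\zeta_{R_0}+2j\log\zeta_R$ with $j,k\ge j_0$ come within $\eps/2$ of every sufficiently large real number. Part 2 follows from (\ref{imitate}).
\end{proof}

Let $|f_\infty|=\lim_t|f_t|$, and define
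\[
\Theta_0=(|f_\infty|-1)_+,\qquad\Theta_1=\Theta_0+\sum_{t\ge1}\sum_x(v_t(x)-1)_+,\qquad\Phi_i(f)=\EE[\Theta_i].
\]
The first functional measures the final size of a sweep. The second also counts its high peaks, and comparing the two will identify $c_*$.

\begin{Prop}\label{renewal}
There are a constant $\kappa$ and a function $h$, homogeneous of degree $p$ and with $h(\delta_0)>0$, such that for $f\geq 0$,
\[
|\Phi_0(f)-h(f)|+|\Phi_1(f)-\kappa h(f)|\le\epsilon(|f|)\,|f|^p,
\]
where $\epsilon(\cdot)$ is bounded and nondecreasing and $\epsilon(r)\to0$ as $r\to0$.
\end{Prop}

\begin{proof}
Let $(\Theta,\Phi)$ be either of the two pairs. We first record some properties of $\Phi$. We have $\Theta=0$ unless $\tau(1)<\infty$, and $\Theta$ is unchanged if the process is restarted at any time up to $\tau(1)$. Since $(x-1)_+\le x^q$, Lemma \ref{moment} and Minkowski's inequality give $\Phi(f)\le C|f|^q$. Restarting at $\tau(1)$ and applying Lemma \ref{over}, we get
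\begin{equation}\label{diffuse}
\Phi(f)\le C\chi(\|f\|_\infty/|f|)\,|f|^p\qquad\mbox{if }|f|\le1/2.
\end{equation}
Hence $\Phi(f)\le C|f|^p$ for all $f$. Because (\ref{model}) is linear, $\Phi$ extends to a nonnegative convex function on all of $\ell^1$ with the same bound. It follows that
\begin{equation}\label{lip}
|\Phi(f)-\Phi(g)|\le C(|f|+|g|)^{p-1}|f-g|.
\end{equation}
By (\ref{JL}), $\Phi(f)\ge\Phi_0(\|f\|_\infty\delta_0)\ge c\|f\|_\infty^p$ when $|f|\le1$. Thus, for $\eps<\|\varphi\|_\infty/2$,
\begin{equation}\label{lower}
\Phi(f)\ge c|f|^p\qquad\mbox{if }f\in\cR_\eps\mbox{ and }|f|\le1.
\end{equation}
Fix such an $\eps$. In this proof, $c$ and $C$ do not depend on $\eps$.

\mn{\em Step 1: a growing population renews.} Given $a\ge|f|$ and $K>0$, let $S$ be the first time $t<\tau(ae^K)$ such that $f_t\in\cR_\eps$ and $|f_t|\ge a$. Put $S=\infty$ if there is no such time. We claim that $K=K(\eps)$ can be chosen so that
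\begin{equation}\label{renews}
\EE[\Theta;S=\infty]\le\eps|f|^p\qquad\mbox{whenever }ae^K\le1/2.
\end{equation}
It is enough to consider $\Theta_1$, so the same $K$ will serve for both functionals.

We will take $e^K=\Gamma^{J+1}$, where $\Gamma\ge D\ge2$. Let $\tau_j=\tau(a\Gamma^j)$. Call an index $1\le j\le J$ {\em good} if $\tau_j<\infty$, $|f_{\tau_j}|\le Da\Gamma^j$, and $\|f_{\tau_j}\|_\infty\ge\delta|f_{\tau_j}|$. By the strong Markov property, (\ref{diffuse}), and Lemma \ref{over} with $r=2$ and $r=p$,
\[
\EE[\Theta;j\mbox{ is not good}]\le C(D^{p-2}+\chi(\delta))|f|^p.
\]
Choose $D$ and $\delta$, independently of $\Gamma$ and $J$, so that this is at most $\eps|f|^p/4$. Then the event that fewer than $J/2$ indices are good contributes at most $\eps|f|^p/2$ to $\EE[\Theta]$.

Take $k$, $\Gamma_0$, and $c_1$ from part 1 of Lemma \ref{takeover}, and let $\Gamma=2D\Gamma_0$. Let $G_j$ be the event that $j$ is good and the event in that lemma occurs for the process restarted from $f_{\tau_j}/|f_{\tau_j}|$. On $G_j$ we have $\tau_j+k<\tau_{j+1}$ and $S<\infty$. In particular, $G_j\in\cF_{\tau_{j+1}}$. Let $\hat\PP$ have density $\Theta/\Phi(f)$ with respect to $\PP$. If $j$ is good, then by (\ref{lower}),
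\[
\hat\PP(G_j|\cF_{\tau_j})=\frac{\EE[\Phi(f_{\tau_j+k});G_j|\cF_{\tau_j}]}{\Phi(f_{\tau_j})}\ge cc_1.
\]
Therefore, the $\hat\PP$-probability that at least $J/2$ indices are good and no $G_j$ occurs is at most $(1-cc_1)^{J/2}$. Taking $J$ large proves (\ref{renews}).

\mn{\em Step 2: an approximate renewal equation.} Define $h_x(f)=e^{px}\Phi(e^{-x}f)$. Let $g$ be a probability vector, let $r\ge0$, and apply Step 1 with $f=e^{-x}g$ and $a=e^{r-x}$. The measure
\[
\pi_{g,r}(ds)=e^{ps}\,\PP\big(S<\infty,\ \log(|f_S|/|f|)\in ds\big)
\]
is supported on $[r,r+K]$. It depends neither on $x$ nor on the choice of $\Phi$. Its total mass $|\pi_{g,r}|$ is at most $C$, by (\ref{lower}) and the inequality $\EE[\Phi(f_S);S<\infty]\le\Phi(f)$. From (\ref{renews}), (\ref{lip}), and translation invariance,
\begin{equation}\label{requation}
\bigg|h_x(g)-\int h_{x-s}(\varphi)\,\pi_{g,r}(ds)\bigg|\le C\eps\qquad\mbox{for }x\ge r+K+1.
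\end{equation}

By (\ref{lip}), the functions $h_x$ are equicontinuous on bounded subsets of the separable space $\ell^1$. Hence the averages $n^{-1}\int_0^nh_x\,dx$ converge pointwise along a subsequence. The limit $\bar h$ is homogeneous of degree $p$, and $\bar h(\varphi)\ge c$. Averaging (\ref{requation}) gives
\begin{equation}\label{mass}
\big|\,|\pi_{g,r}|-\bar h(g)/\bar h(\varphi)\big|\le C\eps\qquad\mbox{for all }g\mbox{ and }r.
\end{equation}

\mn{\em Step 3: convergence.} We use a maximum principle, as Erd\H{o}s, Feller, and Pollard (1949) did for the classical renewal theorem. Let $h^*=\limsup_{x\to\infty}h_x(\varphi)$. Choose $x_n\to\infty$ so that $h_{x_n}$ converges pointwise to a function $\tilde h$ with $\tilde h(\varphi)=h^*$. Since $\eps$ is arbitrary, (\ref{requation}) and (\ref{mass}) give $\limsup_xh_x(g)\le h^*\bar h(g)/\bar h(\varphi)$. By scaling, this holds for all $g\ge0$. Thus
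\[
U=h^*\bar h/\bar h(\varphi)-\tilde h
\]
is nonnegative on nonnegative functions, and $U(\varphi)=0$.

For $|f|<1$ we have $\Phi(f)=\EE[\Phi(f_1)]$. Dominated convergence then gives $U(f)=\EE[U(f_1)]$ for all $f\ge0$. Consequently, for the process started from $\varphi$, we have $U(f_k)=0$ a.s.\ for every $k$. By part 2 of Lemma \ref{takeover} and (\ref{lip}),
\[
0\le h^*-\lim_{n\to\infty}h_{x_n-s}(\varphi)=e^{-ps}U(e^s\varphi)\le C\eps\qquad\mbox{for }s\ge s_\eps.
\]
The function $x\mapsto h_x(\varphi)$ is Lipschitz, so the convergence is uniform for $s\in[s_\eps,s_\eps+K]$. Hence there is a $y\ge1$ such that $|h_x(\varphi)-h^*|\le C\eps$ for all $x\in[y,y+K]$.

Now let $x\ge y+K$ be arbitrary, and apply (\ref{requation}) and (\ref{mass}) with $r=x-y-K$. We obtain $|h_x(g)-h^*\bar h(g)/\bar h(\varphi)|\le C\eps$ for all probability vectors $g$. Thus $h_x(g)$ converges uniformly in $g$, and the limit must be $\bar h(g)$. By (\ref{mass}), the limits for $\Phi_0$ and $\Phi_1$ are proportional. Call them $h$ and $\kappa h$. Finally, $h(\delta_0)>0$ by (\ref{JL}).
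\end{proof}

\begin{proof}[Proof of Proposition \ref{single}]
Let the cell begin at time $s=0$, and let $g_t$ be the process started from $1_B$. The variable $V(t,x)$ is at most the corresponding value for the initial state $1$, which has the law of $W_{t-1}$. The two are equal if $x$ is at distance more than $2\ell$ from the complement of the cube. In particular,
\begin{equation}\label{Vtail}
\PP(V(z)>u)\le Cu^{-p}\qquad\mbox{for all }u>0.
\end{equation}
The first assertion now follows from (\ref{M2}), which also shows that Lemma \ref{over} applies to $g$ up to time $\ell$ with $A=C|Q|$.

Fix $y>0$, let $u=yN$, and define
\[
a_L=\frac{u^p}{|Q|}\EE(|g_\ell|/u-1)_+,\qquad a_L'=\frac{u^p}{|Q|}\sum_{z\in Q}\EE(V(z)/u-1)_+.
\]
We can evaluate $a_L'$ directly. For $t\ge\sqrt\ell$, Jensen's inequality, H\"older's inequality, and (\ref{rate}) give
\begin{align*}
0\le\EE(W_\infty-u)_+-\EE(W_t-u)_+&\le\|W_\infty-W_t\|_q\,\PP(W_\infty>u)^{1-1/q}\\
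&\le Cu^{1-p}(u^{p-q}\ell^{-\gamma})^{1/q},
\end{align*}
which is $o(u^{1-p})$ by (\ref{qchoice}). Thus all but $o(|Q|)$ of the terms in the sum equal $\Phi_0(\delta_0/u)+o(u^{-p})$. The others are at most $Cu^{-p}$. By Proposition \ref{renewal},
\begin{equation}\label{peaks}
a_L'\to h(\delta_0)>0.
\end{equation}

To compare $a_L$ with $a_L'$, fix $\rho\in(0,1/2)$. Let $\sigma$ be the first time that $|g_t|\ge\rho u$, let $n=\ell-\lceil\sqrt\ell\,\rceil$, and let $G=\{\sigma\le n\}$. On $G$, put $\tilde g=g_\sigma/u$. For large $L$, Lemma \ref{over} gives
\begin{equation}\label{entry}
\frac{u^p}{|Q|}\EE[|\tilde g|^r;G]\le C\rho^{r-p},\qquad 0\le r\le2.
\end{equation}
On $G^c$ we have $(|g_\ell|/u-1)_+\le((|g_\ell|-|g_n|)/u-1/2)_+$, and $V(t,x)<u$ for $t\le n$. By (\ref{M2}) and (\ref{Vtail}), the event $G^c$ contributes $O(\ell^{-1/2})$ to both $a_L$ and $a_L'$.

On $G$, restart the process at time $\sigma$. At least $\sqrt\ell$ steps remain. By (\ref{rate}) and Lemma \ref{moment}, letting the process run forever changes the two conditional expectations by $o(1)|\tilde g|$ and $o(1)|\tilde g|^q$ respectively. Therefore, by (\ref{entry}),
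\[
a_L=\frac{u^p}{|Q|}\EE[\Phi_0(\tilde g);G]+o(1),\qquad
a_L+a_L'=\frac{u^p}{|Q|}\EE[\Phi_1(\tilde g);G]+o(1).
\]
Apply Proposition \ref{renewal}, using (\ref{entry}) with $r=p$ when $|\tilde g|\le\sqrt\rho$ and with $r=2$ otherwise. This gives
\[
\limsup_{L\to\infty}|a_L'-(\kappa-1)a_L|\le C\big(\epsilon(\sqrt\rho)+\rho^{(2-p)/2}\big).
\]
Letting $\rho\to0$ and using (\ref{peaks}), we see that $\kappa>1$ and $a_L\to h(\delta_0)/(\kappa-1)$. In other words,
\[
\frac{N^p}{|Q|}\EE(|g_\ell|/N-y)_+\to\frac{h(\delta_0)}{\kappa-1}\,y^{1-p}\qquad\mbox{for all }y>0.
\]
These functions of $y$ are convex, so their right derivatives converge as well. Since $|g_\ell|/N-y_Q=|B|/N\to0$, the proposition follows with $c_*=(p-1)h(\delta_0)/(\kappa-1)$.
\end{proof}

\section{Proofs of the results on the torus}

It remains to prove Proposition \ref{product} and Theorem \ref{main}. Fix $s_0>0$, and let $J=\lceil s_0T/\ell\rceil$ and $H=m+J\ell$. Let $f$ be a probability vector. Constants may now depend on $s_0$.

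For $m<t\le H$, let $s(t)$ be the largest multiple of $\ell$ that is less than $t$, and define
\[
\Delta(t,x)=v_t(x)-Z_{s(t)}V(t,x)/N.
\]
Let $\sigma_K=\inf\{t:Z_t>K\}$, so that $\PP(\sigma_K<\infty)\le1/K$. The event $\{t\le\sigma_K\}$ belongs to $\cF_{t-1}$, and it implies that $Z_{t-m}$ and $Z_{s(t)}$ are at most $K$. We apply Lemma \ref{local} with $r=t-s(t)$. The functions $V(t,\cdot)$ and $\bar V$ are independent of $\cF_{s(t)}$, satisfy $0\le V\le\bar V$, and agree outside a deterministic set of $O(N/\ell)$ sites. Therefore
\begin{equation}\label{error}
\begin{split}
\sum_{t=m+1}^H\sum_x\EE[|\Delta(t,x)|^q;t\le\sigma_K]&\le CK^qJN^{1-q}\sum_{r=1}^\ell(r^{1-b}+\ell^{-1})\\
&\le CK^qN^{p-q}\ell^{-\gamma},
\end{split}
\end{equation}
which tends to zero by (\ref{qchoice}).

\begin{proof}[Proof of Proposition \ref{product}]
Let $Z^x_t$ be the mass of the process started from $\delta_x$. For fixed $r$ and large $L$, the variable $Z_r^x$ has the law of $W_r$. By Lemma \ref{moment} and (\ref{M1}), $\EE|Z_m^x-Z_r^x|^q\le C(r^{1-b}+mN^{1-q})$. Hence $Z_m^x\Rightarrow W_\infty$, which is positive. If $Z_m=\sum_xf(x)Z_m^x$ is less than $a/2$, then $f$ gives mass at least $1/2$ to $\{x:Z_m^x<a\}$. Thus $\PP(Z_m<a/2)\le2\PP(Z_m^0<a)$. As $\EE[Z_m]=1$, it follows that $\log Z_m$ is tight.

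Let $S_j$ be the sum of the $y_Q$ in the $j$th slab, and let $\Pi_j=\cE_j/\cE_{j-1}$. List these variables as $y_1,y_2,\dots$, and let $\pi_i=\prod_{k\le i}(1+y_k)$. By (\ref{M1}), $\sum_i\EE|y_i|^q\le C\ell N^{1-q}$, which tends to zero. Applying (\ref{M1}) to $\pi_i-1=\sum_{k\le i}\pi_{k-1}y_k$ then gives $\max_i\EE|\pi_i-1|^q\le C\ell N^{1-q}$. Applying it to $\Pi_j-1-S_j=\sum_k(\pi_{k-1}-1)y_k$ gives
\begin{equation}\label{cross}
\sum_{j=1}^J\EE|\Pi_j-1-S_j|^q\le CJ(\ell N^{1-q})^2\le CN^{p-q}\ell L^{-2}\to0.
\end{equation}

Let $z_j=Z_{m+j\ell}$. Since $Z_t-Z_{t-1}=\sum_x(\eta(t,x)-1)v_t(x)$, we have $z_j=z_{j-1}\Pi_j+D_j$, where
\[
D_j=\sum_{t\mbox{\scriptsize\ in slab }j}\ \sum_x(\eta(t,x)-1)\Delta(t,x)-z_{j-1}(\Pi_j-1-S_j).
\]
Therefore
\begin{equation}\label{variation}
\frac{z_j}{\cE_j}-z_0=\sum_{i=1}^j\frac{D_i}{\cE_{i-1}}-\sum_{i=1}^j\frac{D_i(\cE_i-\cE_{i-1})}{\cE_i\cE_{i-1}}.
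\end{equation}
Define $D_j^K$ in the same way as $D_j$, but with $\Delta(t,x)1_{\{t\le\sigma_K\}}$ and $\min\{z_{j-1},K\}$ in place of $\Delta(t,x)$ and $z_{j-1}$. The $D_j^K$ are martingale differences, and they agree with the $D_j$ unless $\sigma_K<\infty$. By (\ref{M1}), (\ref{error}), and (\ref{cross}), $\sum_j\EE|D_j^K|^q\to0$. In particular, $\sum_jD_j^2\to0$ in probability.

By (\ref{Econv}), $\max_{j\le J}|\log\cE_j|$ is tight. Applying (\ref{M1}) to $\sum_iD_i^K\min\{K,1/\cE_{i-1}\}$ and then letting $K\to\infty$ shows that the first sum in (\ref{variation}) tends to zero in probability, uniformly in $j\le J$. The quadratic variation $\sum_i(\cE_i-\cE_{i-1})^2$ is tight, by the weak $L^1$ inequality of Burkholder (1966) for the square function. By the Cauchy--Schwarz inequality, the second sum also tends to zero. Since $\log z_0$ is tight, this proves the proposition when $t$ is a multiple of $\ell$. For other $t$, write $v=Z_{s(t)}V/N+\Delta$ in the last slab. Then (\ref{M1}), (\ref{error}), and $\ell N^{1-q}\to0$ show that $Z_t-Z_{s(t)}\to0$ in probability.
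\end{proof}

We now turn to the genealogy. Given the weights, let $\xi^1,\dots,\xi^n$ be independent paths with the law $\mu$ in (\ref{polymer}). Fix $\delta>0$, and call a cell $Q$ in the first $J$ slabs {\em active} if $y_Q>\delta$ or $\max_{z\in Q}V(z)>\delta N$. Cells are active independently, with a common probability $\varrho$. By Proposition \ref{single} and (\ref{Vtail}), $\varrho$ is of exact order $|Q|N^{-p}$ for fixed $\delta$. If $n_L$ is the number of cells in the first $J$ slabs, then $n_L\varrho$ is bounded away from zero and infinity.

The first lemma shows that lineages rarely coalesce outside the active cells. Two paths may meet many times in one sweep, so it is important to count only their last meeting, which is the first one seen backwards in time.

\begin{Lemma}\label{quiet}
Let $G$ be the event that $\xi^1$ and $\xi^2$ meet after time $m$ and that their last meeting is not in an active cell. Then $\lim_{\delta\to0}\limsup_{L\to\infty}\PP(G)=0$.
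\end{Lemma}

\begin{proof}
Given the weights, the probability that the last meeting is at $z=(t,x)$ is $f_t(x)^2U(z)/Z_H^2$. Here $U(z)$ is the total weight of pairs of paths from $z$ to time $H$ that do not meet again. Two such paths use different weights, so $\EE[U(z)|\cF_t]\le1$.

Outside the active cells, $V(z)\le\delta N$. On the event that $\sigma_K=\infty$ and $|\Delta(z)|\le1$ for all $z$, we therefore have
\[
Z_H^2\,\PP(G|\cF_H)\le2\sum_{z}\eta(z)^2U(z)\bigg(\frac{K^2V(z)^2}{N^2}1_{\{V(z)\le\delta N\}}+|\Delta(z)|^q1_{\{t\le\sigma_K\}}\bigg).
\]
The sum has $O(N^p)$ terms, and (\ref{Vtail}) gives $\EE[V(z)^2;V(z)\le\delta N]\le C(\delta N)^{2-p}$. By (\ref{error}), the right-hand side has mean at most $CK^2\delta^{2-p}+o(1)$, and the event on which the bound holds has probability at least $1-1/K-o(1)$. Thus
\[
\PP(G)\le CK^4\delta^{2-p}+1/K+\PP(Z_H<1/K)+o(1).
\]
Since $\log Z_H$ is tight, the lemma follows on letting $L\to\infty$, then $\delta\to0$, and then $K\to\infty$.
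\end{proof}

The next lemma gives the coin-flipping description of a sweep. Let $x_Q=(y_Q)_+/(1+(y_Q)_+)$.

\begin{Lemma}\label{coins}
Fix $\delta>0$, and let $L\to\infty$.
\begin{enumerate}
\item Given the weights, consider the indicators that $\xi^1$ visits $Q$, as $Q$ ranges over the active cells. The total variation distance between their joint law and that of independent Bernoulli variables with means $x_Q$ tends to zero in probability.
\item The probability that $\xi^1$ and $\xi^2$ both visit some active cell without meeting in that cell tends to zero.
\end{enumerate}
\end{Lemma}

\begin{proof}
We compare environments with and without some of the sweeps. Fix $k\ge1$, and let $I$ be a uniformly chosen set of $k$ cells, independent of $\eta$. Obtain $\eta^*$ from $\eta$ by replacing the weights in each cell of $I$ by an independent copy conditioned to make the cell active. For any property of a set of cells and an environment, the expected number of sets of $k$ active cells having the property in $\eta$ is
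\begin{equation}\label{palm}
\binom{n_L}k\varrho^k\,\PP\big((I,\eta^*)\mbox{ has the property}\big).
\end{equation}
The factor in front is bounded. If $R$ is the number of active cells, then the law of $\eta^*$ has density $\binom Rk/(\binom{n_L}k\varrho^k)$ with respect to the law of $\eta$. This density is bounded in $L^2$, because $R$ is binomial with mean of order one. Hence Proposition \ref{product} also holds in the environment $\eta^*$.

Use stars for quantities computed from $\eta^*$. We have $Z_m^*=Z_m$, and $y_Q\to0$ in probability for $Q\in I$. Proposition \ref{product}, applied in both environments, gives
\begin{equation}\label{ratio}
\frac{Z_H}{Z_H^*}\prod_{Q\in I}(1+y_Q^*)\to1\quad\mbox{in probability}.
\end{equation}
A path visits at most $2^d$ cells in each slab, so any fixed path visits a cell of $I$ with probability at most $Ck|Q|/N$. Since $I$ is independent of $\eta$, it follows that $\mu(\mbox{avoid }I)\to1$ in probability. Paths that avoid $I$ have the same weight in both environments. Therefore
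\[
\mu^*(\mbox{avoid }I)=\frac{Z_H}{Z_H^*}\,\mu(\mbox{avoid }I)=\prod_{Q\in I}(1-x_Q^*)+o(1)
\]
in probability, where we used $y_Q^*\ge-|Q|/N$. By (\ref{palm}) and the tightness of $R$, the corresponding approximation holds in $\eta$ simultaneously for all sets of active cells. Part 1 follows by inclusion--exclusion.

For part 2, take $k=1$ and $I=\{Q\}$. Let $Y^*$ be the total weight in $\eta^*$ of the pairs of paths that both visit $Q$ and do not meet in $Q$. By (\ref{palm}), we must show that $Y^*/(Z_H^*)^2\to0$ in probability. By (\ref{ratio}), $1/Z_H^*$ is tight, so it suffices to show that $Y^*\to0$.

Let $Y_0$ be the total weight of the single paths that visit $Q$, when all weights in $Q$ are replaced by $1$. Its mean is the probability that simple random walk visits the randomly chosen cell, so $\EE[Y_0]\le C|Q|/N$. Two paths that do not meet in $Q$ use different weights there, and conditioning $Q$ to be active increases a nonnegative expectation by a factor of at most $1/\varrho$. Thus
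\[
\EE[Y^*\,|\,Q\mbox{ and the weights outside }Q]\le Y_0^2/\varrho.
\]
In probability, the right-hand side is of order at most $(|Q|/N)^2N^p/|Q|=|Q|N^{p-2}$. This tends to zero because $|Q|\le N^{(2-p)/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $0<s_1<\dots<s_r<s_0$. For large $L$ we have $H_L\ge H$. The genealogy during the last $H$ generations depends on earlier weights only through the normalized state at time $H_L-H$. Conditioning on that state, we may assume that $H_L=H$.

Read backwards in time, a path with law $\mu$ is a Markov chain whose transition probabilities are those used to choose parents. We can therefore construct the genealogy from $\xi^1,\dots,\xi^n$. Call the smallest label in a block its representative. Going backwards in time, let each block follow the path of its representative, and merge blocks when they occupy the same site. When two blocks merge, their representatives have been representatives at all later times. The merger is thus at the last meeting of their two paths.

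Following Durrett and Schweinsberg (2005), we couple this process with a coalescent in which sweeps are instantaneous. Given the weights, mark each label at each cell $Q$ independently with probability $x_Q$. Go through the cells in decreasing order of time, using a fixed order within each slab. At each cell, merge the blocks whose representatives are marked. Let $\Upsilon_L(s)$ be the partition obtained from the slabs contained in $(H-\lfloor sT\rfloor,H]$.

Because the $x_Q$ are i.i.d., this sequence of partitions is a Markov chain. When it has $j$ blocks, the probability that a given $k\ge2$ of them, and no others, merge at the next cell is
\[
\EE[x_Q^k(1-x_Q)^{j-k}]=\frac{|Q|}{N^p}(\lambda_{j,k}+o(1)),
\]
by (\ref{vague}) and the fact that $x^{-2}\Lambda(dx)$ is the image of $\nu$. The partition $\Upsilon_L(s)$ uses $(s+o(1))N^p/|Q|$ cells. Hence the finite-dimensional distributions of $\Upsilon_L$ converge to those of the $\Lambda$-coalescent.

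Consider the following conditions.
\begin{enumerate}
\item No slab contains two active cells, and no slab containing one of the times $H-\lfloor s_iT\rfloor$ contains an active cell.
\item For every active cell $Q$, the labels marked at $Q$ are exactly those whose paths visit $Q$.
\item Any two of the paths that visit the same active cell meet in that cell.
\item If two of the paths meet after time $m$, then their last meeting is in an active cell.
\item At most one label is marked at each cell that is not active.
\end{enumerate}
Suppose that they all hold. By conditions 4 and 5, neither process changes in a slab with no active cell. Consider a slab with an active cell $Q$, and suppose that the two processes agree on entering it. By conditions 1 and 4, only blocks whose representatives visit $Q$ can merge in the genealogy. By condition 3, no two of these representatives can both remain representatives throughout the slab. Thus these blocks merge into one. By conditions 2 and 5, the other process makes the same change. It follows, using condition 1 again, that $\Psi_L(s_i)=\Upsilon_L(s_i)$ for $i=1,\dots,r$.

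For fixed $\delta$, condition 1 fails with probability $O(1/J)$. By Lemma \ref{coins} and the conditional independence of the paths, we can couple the marks with the paths so that conditions 2 and 3 fail with probability tending to zero. Condition 4 is covered by Lemma \ref{quiet}. By Proposition \ref{single}, condition 5 fails with probability at most
\[
\binom n2n_L\,\EE[x_Q^2;y_Q\le\delta]\le Cn^2\delta^{2-p}.
\]
Letting $L\to\infty$ and then $\delta\to0$ completes the proof.
\end{proof}

\bigskip
\begin{center}
{\bf {\Large References}}
\end{center}

\mn B. von Bahr and C.-G. Esseen (1965). Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. {\it Ann. Math. Statist.} {\bf 36}, 299--303.

\mn G. Birzu, O. Hallatschek, and K. S. Korolev (2021). Genealogical structure changes as range expansions transition from pushed to pulled. {\it Proc. Natl. Acad. Sci. USA} {\bf 118}.

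\mn E. Bolthausen (1989). A note on the diffusion of directed polymers in a random environment. {\it Comm. Math. Phys.} {\bf 123}, 529--534.

\mn \'E. Brunet and B. Derrida (2000). Probability distribution of the free energy of a directed polymer in a random medium. {\it Phys. Rev. E} {\bf 61}, 6789--6801.

\mn \'E. Brunet, B. Derrida, and D. Simon (2008). Universal tree structures in directed polymers and models of evolving populations. {\it Phys. Rev. E} {\bf 78}, 061102.

\mn D. L. Burkholder (1966). Martingale transforms. {\it Ann. Math. Statist.} {\bf 37}, 1494--1504.

\mn F. Comets, T. Shiga, and N. Yoshida (2003). Directed polymers in a random environment: path localization and strong disorder. {\it Bernoulli} {\bf 9}, 705--723.

\mn F. Comets and N. Yoshida (2006). Directed polymers in random environment are diffusive at weak disorder. {\it Ann. Probab.} {\bf 34}, 1746--1770.

\mn A. Cortines (2016). The genealogy of a solvable population model under selection with dynamics related to directed polymers. {\it Bernoulli} {\bf 22}, 2209--2236.

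\mn J. T. Cox (1989). Coalescing random walks and voter model consensus times on the torus in $\Z^d$. {\it Ann. Probab.} {\bf 17}, 1333--1366.

\mn A. Dunlap, Y. Gu, and T. Komorowski (2023). Fluctuation exponents of the KPZ equation on a large torus. {\it Comm. Pure Appl. Math.} {\bf 76}, 3104--3149.

\mn R. Durrett and J. Schweinsberg (2005). A coalescent model for the effect of advantageous mutations on the genealogy of a population. {\it Stochastic Process. Appl.} {\bf 115}, 1628--1657.

\mn J.-P. Eckmann and C. E. Wayne (1989). The largest Liapunov exponent for random matrices and directed polymers in a random environment. {\it Comm. Math. Phys.} {\bf 121}, 147--175.

\mn P. Erd\H{o}s, W. Feller, and H. Pollard (1949). A property of power series with positive coefficients. {\it Bull. Amer. Math. Soc.} {\bf 55}, 201--204.

\mn H. Furstenberg and H. Kesten (1960). Products of random matrices. {\it Ann. Math. Statist.} {\bf 31}, 457--469.

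\mn L. Gross (1975). Logarithmic Sobolev inequalities. {\it Amer. J. Math.} {\bf 97}, 1061--1083.

\mn Y. Gu and T. Komorowski (2024). KPZ on torus: Gaussian fluctuations. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 60}, 1570--1618.

\mn S. Junk (2022). Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv:2202.02907.

\mn S. Junk (2023). Local limit theorem for directed polymers beyond the $L^2$-phase. arXiv:2307.05097.

\mn S. Junk and H. Lacoin (2024). The tail distribution of the partition function for directed polymers in the weak disorder phase. arXiv:2405.04335.

\mn S. Junk and H. Lacoin (2026). Local limit theorem for directed polymers in a random environment in the full weak disorder regime. arXiv:2611.02998.

\mn O. Kallenberg (2002). {\it Foundations of Modern Probability}. 2nd ed. New York, Springer.

\mn H. Kesten (1973). Random difference equations and renewal theory for products of random matrices. {\it Acta Math.} {\bf 131}, 207--248.

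\mn J. Krug and P. Meakin (1990). Universal finite-size effects in the rate of growth processes. {\it J. Phys. A} {\bf 23}, L987--L994.

\mn M. Ledoux (2001). {\it The Concentration of Measure Phenomenon}. Providence, American Mathematical Society.

\mn J. Pitman (1999). Coalescents with multiple collisions. {\it Ann. Probab.} {\bf 27}, 1870--1902.

\mn S. Sagitov (1999). The general coalescent with asynchronous mergers of ancestral lines. {\it J. Appl. Probab.} {\bf 36}, 1116--1125.

\mn J. Schweinsberg (2003). Coalescent processes obtained from supercritical Galton--Watson processes. {\it Stochastic Process. Appl.} {\bf 106}, 107--139.

\end{document}
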